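\documentclass{article}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Xs}{X^{\mathrm{sp}}}
\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\paragraph{Proof:}}{\hfill$\square$\medskip}

\begin{document}

\title{Social Cost in One-Sided Matching Mechanisms:\\ A Truthful Subpolynomial Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study truthful mechanisms without money for one-sided matching, when the cost of an agent for an item is their distance in a metric space. Since the problem was posed in 2016, the best known approximation ratio for the social cost has been $n$, which is achieved by Random Priority. We give a cardinal mechanism that is truthful in expectation and has approximation ratio $2^{O(\sqrt{\log n})}$. The mechanism does not know the metric, uses no extra capacity and always matches every agent. Thus Random Priority, which is asymptotically optimal for normalized social welfare, is far from optimal for metric social cost. Our main tool is a way of collecting VCG payments in the form of lotteries over the items themselves, while keeping both the incentives and the capacity constraints exact.
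\end{abstract}

\section{Introduction}

In \emph{one-sided matching}, a planner has to give one item to each of $n$ agents, with no item given twice and no money changing hands \cite{HZ}. School seats, parking places and family doctors are allocated in this way. Preferences are private, so a \emph{mechanism} has to ask for them. An \emph{ordinal} mechanism asks for rankings. A \emph{cardinal} mechanism asks for numbers, which also describe how an agent compares lotteries. A mechanism is \emph{truthful} if no agent can improve her expected outcome by lying.

The standard truthful mechanism is \emph{Random Priority}, in which the agents pick items one after another in a random order. A recurring question is whether any mechanism does better. For social welfare with normalized valuations, the answer is no. Random Priority is asymptotically the best truthful mechanism \cite{FFZ}. Christodoulou et al.~\cite{CFFGZZ} showed that, for unit-sum valuations, every mechanism has Price of Anarchy $\Omega(\sqrt n)$, so that neither cardinal reports nor giving up truthfulness helps. They suggested that stronger guarantees might come from structure in the preferences.

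A natural kind of structure is a metric. Agents and items are points, an agent wants a nearby item, and the planner wants to minimize the \emph{social cost}, the sum of the distances between matched pairs. Caragiannis et al.~\cite{CFFHT} introduced this mechanism design problem and proved that Random Priority has approximation ratio at most $n$. That analysis is almost tight: the ratio of Random Priority is $\Omega(n/\sqrt{\log n})$ \cite{CHHHR}. To our knowledge, no truthful mechanism with a better guarantee has been found, even when the locations of the items are public and the agents report their own locations.

\subsection{Our results}

We give a truthful mechanism with approximation ratio $2^{O(\sqrt{\log n})}$ in every metric space. This is smaller than every fixed power of $n$. The mechanism is defined for arbitrary cost vectors and is truthful on that whole domain. It depends on each report only up to positive affine transformations, and the metric appears only in the analysis. We allow more items than agents, so the result covers the capacitated facility assignment problem of \cite{CFFHT}.

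The plan is easy to describe if the agents could burn money. Set aside a random $\eps$-fraction of the agents and run the VCG mechanism on the others. The absent agents leave vacancies, and these keep the total payment down to $O(1/\eps)$ times the optimal cost. The absent agents and the vacant items form a smaller instance, whose optimal cost is only a constant factor larger. Recursing with $\eps=2^{-\sqrt{\log n}}$ gives the bound.

Without money, we let an agent pay by receiving, with some probability, a uniformly random item instead of her own. The difficulty is that this random item belongs to somebody else, whose report may have set the price. Suppose that $c+1$ agents compete for $c$ identical items. The loser takes another item for free, and her bid determines what the winners pay. She has to give up a share of her item that grows with her bid, but if we simply take it from her, she will bid less. Nor can we put a fixed share of each item aside in advance, because the optimal cost may be zero.

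The mechanism of Section~\ref{sec:mech} solves this in two ways. First, each agent gives up the share that would be needed if she were absent, and gets in return the items that the paying agents release. Second, she is occasionally offered the outcome of a market with one competitor fewer, at a random discount. An agent who raises prices without paying for it accepts such offers often enough to free the rest of what is needed. In Section~\ref{sec:feas} we prove that the resulting lotteries are feasible and that the mechanism is truthful (Theorem~\ref{thm:truthful}). This part does not use the metric. In Section~\ref{sec:cost} we bound the social cost (Theorem~\ref{thm:main}).

\subsection{Discussion and related work}

The closest work is that of Caragiannis et al.~\cite{CFFHT}. Besides the bound for Random Priority, they show that serial dictatorship has a constant ratio if all capacities are tripled. Most later work concerns the \emph{distortion} of ordinal mechanisms, and the survey \cite{AFSV} asks what the best distortion is, with and without truthfulness. Anari et al.~\cite{ACR} proved a lower bound of $\Omega(\log n)$. Recently, Charikar et al.~\cite{CHHHR} obtained distortion $O(n^{\log_4 3})$ without incentive constraints, and proved that truthful ordinal mechanisms have distortion $2^{\Omega(\sqrt{\log n})}$. The truthful upper bound remains $O(n)$ in their work. Their lower bound has the same form as our upper bound, but it is for ordinal mechanisms, and we do not claim that our bound is optimal. Both \cite{ACR} and \cite{CHHHR} exploit the fact that all but a few of the agents are cheap to match, as we do.

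Several of our ingredients come from earlier work on incentives. Burning resources in place of payments was studied by Hartline and Roughgarden \cite{HR}. Maximizing a product of utilities, and charging an agent by scaling down her allocation, is the idea of the Partial Allocation mechanism of Cole, Gkatzelis and Goel \cite{CGG}. Abebe et al.~\cite{ACGH} brought it to one-sided matching, using the uniform lottery as an outside option, a random sample of agents, and recursion on the others. Their mechanism approximates the Nash bargaining solution. It gives every sampled agent a uniformly random item with constant probability, which in our setting has an unbounded ratio. We need this probability to vanish with the payments, and most of our work goes into that.

Letting agents whose reports are ignored absorb an imbalance goes back to \cite{GL,Faltings}. Computing an agent's transfer from the market without her is the principle of redistribution mechanisms \cite{Bailey,Cavallo}. Offers at a random price are in the spirit of \cite{BDM}.

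\section{Preliminaries}\label{sec:prelim}

There is a set $N$ of $n$ agents and a set $J$ of $m\ge n$ items. A facility with capacity $c$ is represented by $c$ items at the same point. Agent $k$ has a \emph{cost vector} $f_k\in\RR^J$, and her cost for a lottery $y$ over $J$ is $f_k\cdot y$. A mechanism maps reported cost vectors to one lottery $y_k$ for each agent, such that $\sum_k y_k(j)\le1$ for every item $j$. By the Birkhoff--von Neumann theorem, these lotteries are the marginals of a distribution over matchings in which every agent is matched. The mechanism is \emph{truthful} (in expectation) if reporting $f_k$ minimizes $f_k\cdot y_k$, whatever the others report.

An instance is \emph{metric} if the agents and items are points of a metric space with distance $d$, possibly coinciding, and $f_k(j)=d(k,j)$. We write $\OPT$ for the minimum social cost of a matching. A mechanism has \emph{approximation ratio} $T$ if $\sum_k f_k\cdot y_k\le T\cdot\OPT$ on every metric instance. Random Priority is truthful and has ratio at most $n$ \cite{CFFHT}.

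Let $U$ be the uniform lottery over $J$, and let $\delta_j$ be the lottery that always gives $j$. Put
\[
F_k=f_k\cdot U,\qquad u_k(j)=F_k-f_k(j),\qquad [j,q]=q\,\delta_j+(1-q)\,U .
\]
We call $u_k(j)$ the \emph{gain} from $j$. The lottery $[j,q]$ has gain $q\,u_k(j)$, that is, cost $F_k-q\,u_k(j)$. If a report is constant, the mechanism uses $u_k\equiv1$ instead, so every agent has an item with positive gain.

\paragraph{Markets.}
Prices will be computed in an auxiliary market, which contains imaginary copies of the items. A \emph{supply} consists of the following copies of each item, each with a \emph{quality}:
\begin{itemize}
\item an \emph{original}, of quality $1$;
\item $n$ \emph{reserve} copies, of qualities $\frac18,\frac1{16},\dots,\frac1{8n}$;
\item at most one \emph{spare} copy, with a quality in $(0,1)$.
\end{itemize}
The value to agent $k$ of a copy of $j$ with quality $b$ is $b\,u_k(j)$. For a set $A\subsetneq N$, the \emph{market} $A$ assigns distinct copies of positive value to the agents of $A$ so as to maximize the product of the values. Ties are broken by an infinitesimal perturbation that is fixed in advance. Let $P(A)$ be the maximum product. We say that $k$ \emph{holds} the item $x_k(A)$ of her copy. The assigned copies are \emph{sold}. If some copy of an item is sold, then so is its original, and we say that the item is sold.

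Let $P(A;+j)$ be the maximum product after adding a second original of $j$, and let $P(A;-j)$ be the maximum product after deleting the original of $j$. Writing $A\sm k$ for $A\sm\{k\}$, define
\[
v_k(A)=\frac{P(A)}{P(A\sm k)},\qquad q_j(A)=\frac{P(A)}{P(A;+j)},\qquad \bar q_j(A)=\frac{P(A;-j)}{P(A)} .
\]
We call $t_j(A)=1-q_j(A)$ the \emph{price} of $j$. After taking logarithms and adding a large constant to all values, a market is an assignment game \cite{SS}. We use the following standard facts.

\begin{lemma}\label{lem:market}
\begin{enumerate}
\item[(a)] Let $p$ be either $q(A)$ or $\bar q(A)$, and write $x_k=x_k(A)$. Then $p\in(0,1]^J$, and $p_{x_k}u_k(x_k)\ge p_ju_k(j)$ for all $k\in A$ and $j\in J$. A copy of $j$ has quality at least $p_j$ if it is sold, and at most $p_j$ if it is not. Moreover, $q_{x_k}(A)\,u_k(x_k)=v_k(A)$.
\item[(b)] Removing an agent or adding a copy does not decrease any $q_j(A)$.
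\item[(c)] When an agent is removed or a copy is added, every unsold copy remains unsold.
\end{enumerate}
\end{lemma}

In (a), the numbers $-\ln q_j$ and $-\ln\bar q_j$ are the lowest and highest Walrasian prices of the original of $j$ \cite{Leonard,GS}. Unsold copies cost nothing, and all sold copies of an item are equally attractive at Walrasian prices. At the lowest prices, each agent's payoff is her marginal contribution \cite{Demange,Leonard}. Part (b) is Shapley's theorem that agents and objects are complements, while two objects are substitutes \cite{Shapley}. Part (c) holds because the old and new optimal assignments differ along a single alternating path, which starts at the removed agent or the added copy.

We note three consequences. Unsold items have $p_j=1$. Deleting unsold copies does not change $q(A)$: it leaves $P(A)$ unchanged and cannot increase $P(A;+j)$, and (b) gives the opposite inequality. Finally, if $e_j$ reserve copies of $j$ are sold, then
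\begin{equation}\label{eq:reserve}
e_j\,p_j\le \tfrac18\qquad\text{and}\qquad 1/p_j\le 8(e_j+1).
\end{equation}

\section{The mechanism}\label{sec:mech}

The mechanism $M_\eps$ has a parameter $\eps$, which stays the same in all recursive calls. Throughout, $\eps\le\eps_0$ for a sufficiently small absolute constant $\eps_0>0$, and $O(\cdot)$ hides only absolute constants. If $n<\eps^{-20}$, the mechanism runs Random Priority. Otherwise $m\ge\eps^{-20}$, and it proceeds as follows.

\paragraph{Step 0: Sampling.}
Choose a uniformly random set $S$ of $n-\lceil\eps n\rceil$ agents. Put $K=N\sm S$ and $\mu=m-|S|$. Then
\[
|S|\le(1-\eps)m,\qquad \mu\ge\eps m,\qquad \mu\ge|K| .
\]
For this $S$, the mechanism will average over the following independent random variables.
\begin{itemize}
\item \emph{The supply.} Each item has a spare copy with probability $\eps^2$, and its quality is uniform in $(0,1)$.
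\item \emph{The discounts.} For each $i\in S$, the number $a_i$ is uniform in $(0,1)$ with probability $\lambda=1/(\eps^2m)$, and is $0$ otherwise.
\end{itemize}
Quantities written without an argument, such as $x_k$, $q_j$ and $t_j$, refer to the market $S$. We let $\Pi=\sum_{k\in S}t_{x_k}$ be the total payment in this market.

\paragraph{Step 1: Offers.}
Each agent $k\in S$ has the \emph{main offer} $[x_k,q_{x_k}]$, with gain $v_k(S)$. For each $i\in S\sm k$ she also has \emph{offer $i$}, which is
\[
\big[\,j,\;a_i\,q_j(S\sm i)\,\big]\qquad\text{for } j=x_k(S\sm i),
\]
with gain $a_i\,v_k(S\sm i)$. Let $y_k$ be the offer with the largest reported gain, where ties favor the main offer. If $y_k$ is the offer $[j,q]$, we say that $k$ \emph{takes} $j$.

\paragraph{Step 2: Exchange.}
For $A\subseteq S$, define
\[
D_j(A)=\min\{t_j(A),\tfrac12\},\qquad D(A)=\sum_jD_j(A),\qquad Y(A)=\sum_j\max\Big\{\frac1{q_j(A)}-2,\,0\Big\},
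\]
\[
R(A)=\Big(1+\frac\eps2\Big)\Big(\frac1m\sum_jD_j(A)\,\delta_j+\frac{Y(A)}\mu\,U\Big).
\]
Let $h(A)$ be the total mass of the vector $R(A)$. Write $h_k=h(S\sm k)$, and note that $h_k\le h$ by Lemma~\ref{lem:market}(b). Put
\[
z_k=(1-h_k)\,y_k+R(S\sm k)\quad\text{if }h_k\le1,\qquad z_k=U\quad\text{otherwise.}
\]
So agent $k$ gives up a fraction of her lottery to provide the random items that others receive. She is compensated with items whose holders pay, and therefore release part of them. The term $Y$ accounts for very high prices.

\paragraph{Step 3: Shutdown.}
The exchange will be feasible as long as $\Pi$ is small compared with $m$. When $\Pi$ is large, many spare or reserve copies are almost certainly sold, and we use this to turn the market off gradually. Let $X(A)$ be the number of sold copies that are not originals. By Lemma~\ref{lem:market}(c), $X(S\sm k)$ is $X$ or $X-1$. Put $X_0=\lceil\eps^8m\rceil$ and
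\[
G(0)=0,\qquad G(x)=\min\{1,(1+\eps^2)^{x-X_0}\}\quad\text{for }x\ge1 .
\]
With $g_k=G(X(S\sm k))$, let
\[
w_k=(1-g_k)\,z_k+g_k\,U .
\]
Agent $k\in S$ receives the lottery $\EE[w_k]$, where the expectation is over the supply and the discounts.

\paragraph{Step 4: The remaining agents.}
Let $V$ be the set of unsold items in the market $S$, so that $|V|=\mu+X$. In a fixed order, each of the $X$ agents who hold a copy other than an original deletes from $V$ her favorite remaining item. She does not receive it. Let $V'$ be the set of $\mu$ items that are left.

Call the supply \emph{good} if $X\le X_0$ and $\Pi\le\eps^5m$. With $g=G(X)$, put $\theta=1-(1-g)(1-h)$ if the supply is good, and $\theta=1$ otherwise. Lemma~\ref{lem:basic} below shows that $\theta\in[0,1]$. Define the vector $r$ by
\[
r_j=1-\EE\Big[\sum_{k\in S}w_k(j)+(1-\theta)\one[j\in V']\Big].
\]
Let $M_\eps(K,V')_k$ be the lottery that $k$ gets in the recursive call with agents $K$ and items $V'$. Agent $k\in K$ receives
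\begin{equation}\label{eq:sink}
\EE\big[(1-\theta)\,M_\eps(K,V')_k\big]+r/\mu .
\end{equation}
This completes the description. Since $\eps^{10}m\ge\sqrt m$ and $m$ is large, we have $G(1)\le m^{-2}$. By convexity on $[1,X_0]$, it follows that $G(x)\le x/X_0$ for all integers $x\ge 0$.

\section{Feasibility and truthfulness}\label{sec:feas}

In this section the reports are arbitrary and $S$ is fixed. Our main task is to prove that $r\ge0$. Let $\Xs$ be the number of sold spare copies, and let
\[
\alpha_{ij}=1-\frac{q_j(S)}{q_j(S\sm i)}\in[0,t_j]
\]
measure how much cheaper item $j$ becomes when agent $i$ leaves. We begin with three estimates.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] $\Pi\le D+Y+\Xs$ and $h=O(\Pi/(\eps m))$. In particular, $h=O(\eps^4)$ if the supply is good.
\item[(b)] The spare copy of $j$ is sold with probability at most $2\eps^2\,\EE[t_j]$. Moreover, $\EE[\Xs]\le2\eps^2\,\EE[\Pi]$ and $\EE[X]\le2\,\EE[\Pi]$.
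\item[(c)] $\sum_{i\in S}\alpha_{ij}\le\Pi+1$ for every item $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The holders of the original and reserve copies of $j$ pay $t_j(1+e_j)$ in total. We claim that this is at most $D_j+\max\{1/q_j-2,0\}$. If $q_j>1/8$, then $e_j=0$ and $t_j-D_j=\max\{1/2-q_j,0\}$. If $q_j\le1/8$, then $t_j(1+e_j)\le1+1/(8q_j)\le1/q_j-3/2$. Summing over $j$ proves the first inequality. If $q_j<1/2$, then \eqref{eq:reserve} gives $1/q_j\le16\,t_j(1+e_j)$. Hence $Y\le16\Pi$. Together with $D\le\Pi$ and $\mu\ge\eps m$, this gives the bound on $h$.

(b) Fix the spare copies of the other items, and let $t_j^0$ be the price of $j$ when it has no spare copy. By Lemma~\ref{lem:market}(a,b), a sold spare copy has quality at least $1-t^0_j$. So it is sold with probability at most $\eps^2t^0_j$, while the conditional expectation of $t_j$ is at least $(1-\eps^2)t_j^0$. The other two bounds follow because $\sum_jt_j\le\Pi$, and because the holder of a reserve copy pays at least $7/8$.

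(c) Let $x'_i$ be the item of agent $i$ in the assignment that attains $P(S;+j)$. Deleting $i$ from this assignment shows that $P(S\sm i;+j)\ge P(S;+j)/u_i(x'_i)$. Therefore
\[
1-\alpha_{ij}=v_i(S)\,\frac{P(S\sm i;+j)}{P(S;+j)}\ge\frac{v_i(S)}{u_i(x'_i)}\ge q_{x'_i},
\]
that is, $\alpha_{ij}\le t_{x'_i}$. By Lemma~\ref{lem:market}(c), the assignment uses only the added copy and copies that are sold in the market $S$. So the sum is at most $\Pi+t_j$.
\end{proof}

Call the supply \emph{bad} if $X\le X_0$ and $\Pi>\eps^5m$. This is the case that the shutdown misses. We need its probability to be small compared with the expected payment, however small that is.

\begin{lemma}\label{lem:bad}
The supply is bad with probability at most $2\,\EE[\Pi]/m^3$.
\end{lemma}

\begin{proof}
For $B\subseteq J$, let $t^B$ be the prices in the market $S$ after deleting the spare copies of all items outside $B$. Suppose that the supply is bad, and let $B$ be the set of items whose spare copy is sold. Then $|B|\le X_0$ and $t^B=t$, so
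\[
\sum_{j\notin B}t^B_j\ge\Pi-2X_0\ge\eps^5m/2 .
\]
Moreover, no item $j\notin B$ has a spare copy of quality greater than $1-t^B_j$. For a fixed set $B$, the vector $t^B$ is independent of the spare copies outside $B$. So these two events occur together with probability at most $\exp(-\eps^7m/2)$. The number of sets of size at most $X_0$ is $\exp(O(\eps^8\log(1/\eps))\,m)$. Hence the supply is bad with probability at most $\exp(-\eps^7m/3)\le m^{-4}$.

It remains to show that $\EE[\Pi]\ge1/(2m)$ if a bad supply exists. In that case $\sum_jt_j^\emptyset\ge1$, by Lemma~\ref{lem:market}(b). With probability at least $1/2$, every spare copy has quality at most $1-1/m$. Then either some spare copy is sold, and its holder pays at least $1/m$, or none is sold, and $t=t^\emptyset$. In both cases $\Pi\ge1/m$.
\end{proof}

The next lemma is the core of the argument. For a fixed supply, let $L_j$ be the expectation of $\sum_{k\in S}z_k(j)$ over the discounts, and put
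\[
s_j=\frac\eps{20}\Big(t_j+\frac\Pi m\Big)\le\frac\eps{10}.
\]

\begin{lemma}\label{lem:load}
If the supply is good, then every item $j$ satisfies $L_j\le3$ and
\begin{equation}\label{eq:load}
L_j+(1-h)\one[j\in V]\;\le\;1-s_j+3\cdot\one[\text{the spare copy of $j$ is sold}]+\frac{2\Xs}m .
\end{equation}
\end{lemma}

\begin{proof}
Call $i\in S$ a \emph{trigger} for $j$ if $a_i\,q_j(S\sm i)>q_j$. These events are independent for different $i$, and have probabilities $\lambda\alpha_{ij}$. By Lemma~\ref{lem:basic}(c),
\begin{equation}\label{eq:trigger}
\Pr[j\text{ has a trigger}]\le\lambda\sum_{i\in S}\alpha_{ij}\le2\eps^3 .
\end{equation}
By Lemma~\ref{lem:market}(a), the main offer of agent $k$ has gain at least $q_ju_k(j)$, and her offer $i$ has gain at least $a_iq_j(S\sm i)u_k(j)$. This has two consequences.
\begin{itemize}
\item An agent can take $j$ through offer $i$ only if $i$ is a trigger for $j$.
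\item Suppose that $j$ has a trigger, and let $i^*$ maximize $a_iq_j(S\sm i)$; it is almost surely unique. Then every agent other than $i^*$ who takes $j$ does so through offer $i^*$, and so holds $j$ in the market $S\sm i^*$.
\end{itemize}
In particular, an agent who takes $j$ puts weight at most $t_j$ on $U$. By Lemma~\ref{lem:market}(c), the number of agents who take $j$ is at most the number of its holders in the market $S$, plus one if $j$ has a trigger.

Write $L_j=L_j^1+L_j^2+L^3$. Here $L^1_j$ comes from the terms $\delta_j$ in the offers, $L^2_j$ comes from the terms $\delta_j$ in the vectors $R(S\sm k)$, and $L^3$ comes from all the terms $U$.

The expected total weight on $U$ in the lotteries $y_k$ is at most $(1+2\eps^3)\Pi$. Hence
\[
L^3\le\frac1m\Big((1+2\eps^3)\Pi+\Big(1+\frac\eps2\Big)\frac{|S|\,Y}\mu\Big).
\]
Since $\frac1\mu-\frac{|S|}{m\mu}=\frac1m$, we get $h-L^3\ge\frac1m\big((1+\frac\eps2)(D+Y)-(1+2\eps^3)\Pi\big)$. By Lemma~\ref{lem:basic}(a),
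\begin{equation}\label{eq:L3}
L^3\le h-\frac{\eps\Pi}{3m}+\frac{2\Xs}m=O(\eps^4).
\end{equation}
Next, since $|S|\le(1-\eps)m$,
\begin{equation}\label{eq:L2}
L^2_j=\frac{1+\eps/2}m\sum_{i\in S}D_j(S\sm i)\le\Big(1-\frac\eps2\Big)D_j .
\end{equation}
Finally, when $j$ has a trigger, the agents who take it receive at most $4$ units of it in total, by \eqref{eq:reserve} applied to the market $S\sm i^*$. So, if $j$ has $n_j$ holders in the market $S$,
\begin{equation}\label{eq:L1}
L^1_j\le n_jq_j+8\eps^3 .
\end{equation}
As $n_jq_j\le2+\frac18$, these bounds give $L_j\le3$. This also proves \eqref{eq:load} when the spare copy of $j$ is sold. Assume from now on that it is not.

\medskip\noindent\emph{Case 1: $j\in V$.} The item is unsold in every market $S\sm i$ as well. So $L^1_j=L^2_j=t_j=0$, and \eqref{eq:load} follows from \eqref{eq:L3}.

\medskip\noindent\emph{Case 2: $t_j\ge1/4$.} If $e_j=0$, then $n_jq_j+L^2_j\le1-t_j+(1-\frac\eps2)D_j\le1-\frac\eps8$. If $e_j\ge1$, then $n_jq_j+L^2_j\le\frac14+\frac12$ by \eqref{eq:reserve}. In both cases $L_j\le1-\frac\eps8+O(\eps^3)\le1-s_j$.

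\medskip\noindent\emph{Case 3: $j$ is sold and $t_j<1/4$.} Now $j$ has a single holder $k$, and it has at most one holder in each market $S\sm i$. Write $t=t_j$ and $\alpha_i=\alpha_{ij}$. For $i\in S\sm k$, put
\[
\beta_i=1-\frac{v_k(S)}{v_k(S\sm i)}=1-\frac{v_i(S)}{v_i(S\sm k)} .
\]
The two expressions agree because both ratios equal $P(S)P(S\sm\{i,k\})/\big(P(S\sm i)P(S\sm k)\big)$. Applying Lemma~\ref{lem:market}(a) to each of them gives
\begin{equation}\label{eq:beta}
\beta_i\ge\alpha_i\qquad\text{and}\qquad\beta_i\ge1-\frac{q_{x_i}(S)}{q_{x_i}(S\sm k)} .
\end{equation}
So $\beta_i$ bounds the effect of $k$ on the price that $i$ pays. Split the total as
\[
W=\sum_{i\ne k}\alpha_i\le2\eps^5m,\qquad Z=\sum_{i\ne k}(\beta_i-\alpha_i).
\]
We will see that $W$ is covered by a smaller $L^2_j$, and $Z$ by a smaller $L^1_j$.

\emph{The effect of $k$ on $h$.} Every sold item other than $j$ has a holder $i\ne k$. So \eqref{eq:beta} gives
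\[
D(S)-D(S\sm k)\le t+W+Z .
\]
Consider an item $\ell$ with $q_\ell<1/2$. It has at least $1/(8q_\ell)$ holders by \eqref{eq:reserve}, and $k$ is not one of them. By \eqref{eq:beta}, its contribution to $Y(S)-Y(S\sm k)$ is at most $\beta_i/q_\ell$ for each of its holders $i$, and hence at most $8$ times the sum of their $\beta_i$. Such items have at most $2\Pi$ holders in total, and $\alpha_i\le t$. Therefore
\[
Y(S)-Y(S\sm k)\le8Z+16\,\Pi\,t .
\]
It follows that $h-h_k\le(1+\frac\eps2)\frac Wm+O(\eps)\lambda Z+O(\eps^2)t$. We also have $h-h_k\le h\le\frac13$, so
\begin{equation}\label{eq:influence}
h-h_k\le\Big(1+\frac\eps2\Big)\frac Wm+\frac13\min\{1,\lambda Z\}+O(\eps^2)\,t .
\end{equation}

\emph{The term $L^2_j$.} We have $D_j(S\sm i)=t-q_j(S\sm i)\,\alpha_i\le t-(1-t)\alpha_i$. Summing over $i\in S$,
\begin{equation}\label{eq:L2fine}
L^2_j\le\Big(1-\frac\eps2\Big)t-\Big(1+\frac\eps2\Big)\frac Wm+O(\eps^2)\,t .
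\end{equation}

\emph{The term $L^1_j$.} Let $\omega=1-\prod_{i\ne k}(1-\lambda\alpha_i)\le2\eps^3$. Since $1-\lambda\beta_i\le(1-\lambda\alpha_i)(1-\lambda(\beta_i-\alpha_i))$, agent $k$ chooses her main offer with probability
\[
\prod_{i\ne k}(1-\lambda\beta_i)\le(1-\omega)\,e^{-\lambda Z}.
\]
At most two agents take $j$ through other offers. One is the holder of $j$ in the market $S\sm i^*$. This needs a trigger, which has probability at most $\omega+\lambda\alpha_k\le\omega+\lambda t$. The other is $i^*$ herself. This needs a trigger $i$ such that the holder of $j$ in the market $S\sm i$ is also a trigger, which has probability at most $\sum_i\lambda\alpha_i\cdot\lambda t\le\lambda t$. Hence
\[
L^1_j\le(1-h_k)(1-t)(1-\omega)\,e^{-\lambda Z}+\omega+2\lambda t .
\]
The coefficient of $e^{-\lambda Z}$ is at least $2/3$, and $1-e^{-x}\ge\frac12\min\{1,x\}$ for $x\ge0$. Also,
\[
(1-h_k)(1-t)(1-\omega)+\omega\le1-t-h_k+th+\omega(t+h).
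\]
Using Lemma~\ref{lem:basic}(a) and $\lambda\le\eps^{18}$, we conclude that
\begin{equation}\label{eq:L1fine}
L^1_j\le1-t-h_k-\frac13\min\{1,\lambda Z\}+O(\eps^2)\Big(t+\frac\Pi m\Big).
\end{equation}
Now add \eqref{eq:L3}, \eqref{eq:L2fine} and \eqref{eq:L1fine}, and apply \eqref{eq:influence}. The terms in $W$ and $Z$ cancel, leaving
\[
L_j\le1-\frac\eps2\,t-\frac{\eps\Pi}{3m}+\frac{2\Xs}m+O(\eps^2)\Big(t+\frac\Pi m\Big),
\]
which implies \eqref{eq:load}.
\end{proof}

For a particular supply, an item may still be overloaded because spare copies are sold. The slack $s_j$ pays for this on average.

\begin{lemma}\label{lem:feasible}
For every item $j$, $\;\EE\big[\sum_{k\in S}w_k(j)+(1-\theta)\one[j\in V]\big]\le1$.
\end{lemma}

\begin{proof}
Fix the supply, and let $Q_j$ be the expectation over the discounts of the quantity in brackets. We claim that
\begin{equation}\label{eq:Q}
Q_j\le1-s_j+3\cdot\one[\text{the spare copy of $j$ is sold}]+\frac{2\Xs}m+\frac{3X}{m^2}+m\cdot\one[\text{the supply is bad}].
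\end{equation}
If $X>X_0$, then every $w_k$ equals $U$ and $\theta=1$, so $Q_j\le1-\eps$. If the supply is bad, then $Q_j\le m$. If it is good, then $g-\eta\le g_k\le g$ for all $k$, where $\eta=\eps^2g+X/m^2$. Since $L_j\le3$,
\[
Q_j\le(1-g)\big(L_j+(1-h)\one[j\in V]\big)+3\eta+(1-\eps)g .
\]
The claim follows from Lemma~\ref{lem:load}, because $1-\eps+3\eps^2\le1-s_j$.

Take expectations in \eqref{eq:Q}. By Lemmas~\ref{lem:basic}(b) and~\ref{lem:bad}, the last four terms contribute $O(\eps^2)\,\EE[t_j+\Pi/m]$, which is at most $\EE[s_j]$.
\end{proof}

\begin{theorem}\label{thm:truthful}
For arbitrary cost vectors, $M_\eps$ is a well-defined and truthful mechanism.
\end{theorem}

\begin{proof}
We use induction on $n$, and fix $S$. Lemma~\ref{lem:feasible} and $V'\subseteq V$ give $r\ge0$. The entries of $r$ sum to $m-|S|-\mu\,\EE[1-\theta]=\mu\,\EE[\theta]$, so \eqref{eq:sink} is a lottery. Since $|K|\le\mu$, the definition of $r$ shows that each item is given out with total probability at most $1$.

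The reports of the agents in $K$ do not affect $\theta$, $V'$ or $r$. By induction, these agents cannot gain by lying.

Consider an agent $k\in S$ with a non-constant cost vector, and fix the supply and the discounts. Her report does not affect $h_k$, $R(S\sm k)$ or $g_k$. So it suffices to show that telling the truth maximizes her true gain from $y_k$. Suppose that under some report she holds a copy of $j$ with quality $b$ in a market $A$, and let $P'$ be the product of the other agents' values in that assignment. By Lemma~\ref{lem:market}(a), the market then has $q_j(A)=bP'/P(A\sm k)$. The assignment is also available under her true report. So her true gain $q_j(A)\,u_k(j)$ is at most the value that $v_k(A)$ takes when she tells the truth. Thus lying improves none of her offers, and when she tells the truth she gets the best of them.
\end{proof}

\section{Social cost guarantees}\label{sec:cost}

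We now assume that the instance is metric, that the reports are truthful and that $n\ge\eps^{-20}$. Expectations in this section include the choice of $S$. Fix an optimal matching $\sigma$, and put $o_k=f_k(\sigma_k)$. For an agent with constant costs, $u_k$ now denotes her true gain, which is zero. The inequalities $u_k(x_k)\ge0$ and $p_{x_k}u_k(x_k)\ge p_ju_k(j)$ still hold for her.

Let $\Lambda(j)$ be the average distance from item $j$ to the $m$ items. Write $\Lambda(B)=\sum_{j\in B}\Lambda(j)$ and $\bar\Lambda=\Lambda(J)/m$. The triangle inequality gives
\begin{equation}\label{eq:triangle}
|F_k-\Lambda(j)|\le f_k(j)\le F_k+\Lambda(j),\qquad |\Lambda(j)-\Lambda(j')|\le d(j,j')\le\Lambda(j)+\Lambda(j').
\end{equation}
In particular,
\[
u_k(j)\le\Lambda(j),\qquad \Lambda(j)\ge\bar\Lambda/2,\qquad \sum_{k\in N}F_k\le\OPT+m\bar\Lambda .
\]

The market maximizes a product of gains, so it gives little weight to agents who are far from most items. The next lemma shows that its assignment is nevertheless nearly optimal. It also shows that the items which $\sigma$ gives to absent agents are cheap.

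\begin{lemma}\label{lem:potential}
Fix a supply and a market $A$, and let $x_k$ and $e_j$ refer to this market. Let $p$ be $q(A)$ or $\bar q(A)$, and put $\rho_j=1/p_j$. Then
\[
\sum_{k\in A}f_k(x_k)+\sum_je_j\Lambda(j)+\sum_{k\in N\sm A}\Lambda(\sigma_k)(\rho_{\sigma_k}-1)\le19\,\OPT .
\]
\end{lemma}

\begin{proof}
Fix $k\in A$, and write $F=F_k$, $f=f_k(x_k)$, $o=o_k$ and $\rho'=\min\{\rho_{x_k},10\}$. We claim that
\begin{equation}\label{eq:pointwise}
f+\Lambda(x_k)(\rho'-1)\le19\,o+\Lambda(\sigma_k)(\rho_{\sigma_k}-1).
\end{equation}
If $F\le o$, then $f\le o$ and $\Lambda(x_k)\le F+f\le2o$, and the claim follows. Otherwise Lemma~\ref{lem:market}(a) gives $(F-o)\rho'\le(F-f)\rho_{\sigma_k}$. Using $a^2/b\ge2a-b$ for $b>0$, we get
\[
(F-o)\,\rho_{\sigma_k}\ge\rho'\,\frac{(F-o)^2}{F-f}\ge\rho'\,(F+f-2o).
\]
Subtracting $F-o$ from both sides,
\[
(F-o)(\rho_{\sigma_k}-1)\ge(F+f)(\rho'-1)+f-(2\rho'-1)\,o .
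\]
This implies \eqref{eq:pointwise}, because $\Lambda(\sigma_k)\ge F-o$ and $\Lambda(x_k)\le F+f$.

An item with $\rho_j>1$ has at least $1+e_j$ holders, and every item satisfies
\[
(1+e_j)\big(\min\{\rho_j,10\}-1\big)\ge\rho_j-1+e_j .
\]
For $\rho_j\le10$ this holds because $e_j\ge1$ implies $\rho_j\ge8$. For $\rho_j>10$ it holds because $\rho_j\le8(e_j+1)$. So the sum of the left sides of \eqref{eq:pointwise} over $k\in A$ is at least
\[
\sum_{k\in A}f_k(x_k)+\sum_je_j\Lambda(j)+\sum_j\Lambda(j)(\rho_j-1).
\]
Since the items $\sigma_k$ are distinct, subtracting $\sum_{k\in A}\Lambda(\sigma_k)(\rho_{\sigma_k}-1)$ proves the lemma.
\end{proof}

Let $C_k=f_k(x_k)+t_{x_k}u_k(x_k)$ be the cost of the main offer of agent $k\in S$, and let $C=\sum_{k\in S}C_k$. As $\Lambda(x_k)\le u_k(x_k)+2f_k(x_k)$, we have $t_{x_k}\Lambda(x_k)\le2C_k$. Therefore
\begin{equation}\label{eq:pay}
\sum_jt_j\Lambda(j)\le2C\qquad\text{and}\qquad\Pi\,\bar\Lambda\le4C .
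\end{equation}
Because $S$ is random, the bound for absent agents gives a bound on the payments.

\begin{lemma}\label{lem:payments}
$\EE[C]\le20\,\OPT/\eps$.
\end{lemma}

\begin{proof}
Let $k\in S$, and write $\bar q=\bar q_{\sigma_k}(S\sm k)$. If $u_k(\sigma_k)>0$, then giving $k$ the original of $\sigma_k$ shows that $v_k(S)\ge\bar q\,u_k(\sigma_k)$. Hence
\[
C_k=F_k-v_k(S)\le o_k+(1-\bar q)\,u_k(\sigma_k)\le o_k+\Lambda(\sigma_k)(1/\bar q-1).
\]
If $u_k(\sigma_k)\le0$, then $C_k\le F_k\le o_k$, and the same bound holds.

Let $k$ be uniform in $S$. Then $A=S\sm k$ is a uniformly random set of size $|S|-1$, and $k$ is uniform among the $|K|+1$ agents outside $A$. By Lemma~\ref{lem:potential} with $p=\bar q(A)$,
\[
\EE[C]\le\OPT+\frac{|S|}{|K|+1}\cdot19\,\OPT\le\frac{20}\eps\,\OPT .
\]
\end{proof}

Next we bound the optimal cost $\OPT(K,V')$ of the recursive instance. It is essential that this bound does not depend on $\eps$.

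\begin{lemma}\label{lem:residual}
$\EE[\OPT(K,V')]\le140\,\OPT$ and $\EE[\Lambda(V\sm V')]\le80\,\OPT$.
\end{lemma}

\begin{proof}
Let $K'$ be the set of agents in $S$ who hold a copy other than an original. For each $k\in K\cup K'$, start a walk at $\sigma_k$. As long as the current item is sold, move to $\sigma_i$, where $i$ holds its original. This move is injective and never leads to a starting point. So the walks are finite and disjoint, and they end at distinct items $\pi(k)\in V$. A move through agent $i$ has length at most $f_i(x_i)+o_i$. By Lemma~\ref{lem:potential},
\[
\sum_{k\in K\cup K'}f_k(\pi(k))\le\OPT+\sum_{i\in S}f_i(x_i)\le20\,\OPT .
\]

Let $\Phi=\sum_{k\in K'}F_k\le\sum_{k\in K'}\big(f_k(x_k)+\Lambda(x_k)\big)$. By Lemma~\ref{lem:potential}, the terms $f_k(x_k)$, together with the terms $\Lambda(x_k)$ for reserve copies, sum to at most $19\,\OPT$. By Lemma~\ref{lem:basic}(b), \eqref{eq:pay} and Lemma~\ref{lem:payments}, the terms $\Lambda(x_k)$ for spare copies have expected sum at most $4\eps^2\,\EE[C]\le\OPT$. So $\EE[\Phi]\le20\,\OPT$. For the set $V_0=\pi(K')$, which has size $X$, \eqref{eq:triangle} now gives
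\[
\EE[\Lambda(V_0)]\le40\,\OPT .
\]

Consider the $\ell$-th deletion in Step~4, in which agent $k$ deletes item $j$. Among the $\ell$ items of $V_0$ with the smallest $\Lambda$, some item $j'$ is still present. Then
\[
\Lambda(j)\le F_k+f_k(j)\le F_k+f_k(j')\le2F_k+\Lambda(j').
\]
Summing over $\ell$ gives $\Lambda(V\sm V')\le2\Phi+\Lambda(V_0)$, which proves the second claim.

For the first claim, match each $k\in K$ to $\pi(k)$. If $\pi(k)$ was deleted, move her to an item of $V_0$ that was not deleted. There are enough such items, because exactly $|V_0|$ items were deleted. By \eqref{eq:triangle}, these moves cost at most $\Lambda(V\sm V')+\Lambda(V_0)$. The expected total is at most $(20+80+40)\,\OPT$.
\end{proof}

All other costs are paid once and are not passed on to the recursion, so we can afford a factor polynomial in $1/\eps$ for them.

\begin{lemma}\label{lem:stage}
$\EE\big[\sum_{k\in S}f_k\cdot w_k+\sum_{k\in K}f_k\cdot r/\mu\big]=O(\eps^{-9})\,\OPT$.
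\end{lemma}

\begin{proof}
Let $\hat h=\min\{h,1\}$. We have $g\le X/X_0$ and $\theta\le g+\hat h+\one[\Pi>\eps^5m]$. By Lemma~\ref{lem:basic}, each of $\hat h$, $g$ and $\theta$ has expectation $O(\eps^{-8})\,\EE[\Pi]/m$. If $\zeta$ is any of these three quantities, then \eqref{eq:pay} and Lemma~\ref{lem:payments} give
\begin{equation}\label{eq:level}
\EE[\zeta]\sum_{k\in N}F_k\le\OPT+\EE[\zeta]\,m\bar\Lambda=O(\eps^{-9})\,\OPT .
\end{equation}

For $k\in S$ we have $f_k\cdot y_k\le C_k$. By \eqref{eq:triangle} and Lemma~\ref{lem:market}(b),
\[
f_k\cdot R(S\sm k)\le h_kF_k+\frac2m\sum_jt_j\Lambda(j).
\]
Hence, whether or not $h_k\le1$,
\[
f_k\cdot w_k\le C_k+(\hat h+g)F_k+4C/m .
\]
Summing over $k\in S$ and using \eqref{eq:level} bounds the cost of the agents in $S$.

Now condition on $S$. The vector $r$ has mass $\mu\,\EE[\theta\mid S]$ and $|K|\le\mu$, so \eqref{eq:triangle} gives
\[
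\sum_{k\in K}f_k\cdot r/\mu\le\EE[\theta\mid S]\sum_{k\in K}F_k+\sum_jr_j\Lambda(j).
\]
The first term is covered by \eqref{eq:level}. For the second, note that for every supply
\[
\Lambda(J)\le\sum_{k\in S}\Lambda(x_k)+\Lambda(V)\qquad\text{and}\qquad\Lambda(x_k)-\sum_jw_k(j)\Lambda(j)\le f_k(x_k)+f_k\cdot w_k .
\]
By the definition of $r$,
\[
\sum_jr_j\Lambda(j)\le\EE\Big[\,C+\sum_{k\in S}f_k\cdot w_k+\Lambda(V\sm V')+\theta\,m\bar\Lambda\;\Big|\;S\,\Big].
\]
We have already shown that each of these four terms has expectation $O(\eps^{-9})\,\OPT$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
There is a truthful mechanism without money for one-sided matching with $n$ agents and $m\ge n$ items whose approximation ratio on metric instances is $2^{O(\sqrt{\log n})}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:truthful}, $M_\eps$ is truthful. Let $T(n)$ be its approximation ratio with $n$ agents and any number of items. For $n<\eps^{-20}$ we have $T(n)\le\eps^{-20}$. For larger $n$, the recursive instance is again metric, so \eqref{eq:sink} and Lemmas~\ref{lem:residual} and~\ref{lem:stage} give
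\[
T(n)\le O(\eps^{-9})+140\;T(\lceil\eps n\rceil).
\]
Since $\lceil\eps n\rceil\le2\eps n$ in this range, the recursion has depth at most $1+\log n/\log\frac1{2\eps}$. Take $\eps=\min\{\eps_0,2^{-\sqrt{\log n}}\}$, where $n$ is the initial number of agents. The depth is then $O(\sqrt{\log n})$, and
\[
T(n)\le140^{O(\sqrt{\log n})}\,\eps^{-20}=2^{O(\sqrt{\log n})} .
\]
\end{proof}

\section{Conclusion and Future Work}

For normalized social welfare, a planner loses nothing asymptotically by running Random Priority. For metric social cost, a truthful mechanism can reduce the ratio from nearly linear to subpolynomial. The mechanism does so by simulating prices, and it uses cardinal reports to set them.

Several questions remain. We have no matching lower bound for cardinal mechanisms, and a polylogarithmic or even constant ratio is not excluded. It would also be interesting to know whether a universally truthful mechanism can have a sublinear ratio. Finally, our result is about existence. The constants are large, and we do not know how to evaluate the expectation over the supply in polynomial time. A simple and efficient mechanism with a comparable guarantee would be valuable.

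\end{document}
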